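# A Noncausal Relay Channel with Noncomputable Capacity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wang and Naghshvar gave lower and upper bounds on the capacity of the noncausal relay channel that coincide for degraded channels. This paper shows that no formula of this kind can cover all channels. We construct a single three-node relay channel with finite alphabets and rational transition probabilities, determine its capacity exactly, and show that this number is not computable. Every finite-letter bound with bounded auxiliary alphabets is therefore loose for this channel. The capacity is the same for every lookahead, so the result also holds for the causal and the standard relay channel. The relay in our construction observes an i.i.d. state and has an orthogonal noiseless link to the receiver.

## I. Introduction

The capacity of van der Meulen's relay channel [1] is known only in special cases, the best known being the degraded case solved by Cover and El Gamal [2]. El Gamal, Hassanpour, and Mammen [3] extended the model by letting the relay look ahead. In the *noncausal* relay channel, the relay sees its whole received block before it transmits. Wang and Naghshvar [4] strengthened both the lower and the upper bounds for this channel and found its capacity in the degraded case. The capacity without degradedness was left open.

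This paper shows that the capacity without degradedness can be a noncomputable real number. The obstruction thus appears in one fixed channel. It rules out even a formula designed for that channel alone, whatever finite number of letters and finite auxiliary alphabets it uses.

The construction has two parts. The first is a finite set of tiles in which the largest possible density of certain tiles is noncomputable. This part rests on a theorem of Bowen, Chapman, Lubotzky, and Vidick [5], [6]. The second is a channel whose good codes must assemble these tiles. The sender chooses a matrix $G$, and the receiver suffers the noise $GZ$. The relay knows $Z$ but not $G$. If the sender uses the same matrix twice, the relay can serve both uses with one sum $Z+Z'$, as in Körner–Marton coding [7]. We prove that every good code pairs its matrices in this way and that each departure from the pairing costs a constant number of bits. Because this estimate has no additive error, it gives the capacity exactly.

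Section II gives the model and earlier results. Section III states the main theorem and describes the channel. Sections IV and V prove matching lower and upper bounds. Two lemmas are proved in the appendices.

We use the notation of [8], with logarithms to base 2. The symmetric difference of sets is denoted by $\triangle$, and $x^+=\max\{x,0\}$. A real number is *computable* if some algorithm approximates it to any requested accuracy.

## II. Problem Formulation and Known Results

### A. Relay Channel with Lookahead

The channel is memoryless, has finite alphabets, and has the law $p(y_2|x_1)p(y_3|x_1,x_2,y_2)$. The sender maps a uniform message to $x_1^n$, the relay sends $x_{2i}(y_2^{i+d})$ at time $i$, and the receiver estimates the message from $y_3^n$. The capacity $C_d$ is the supremum of the rates achievable with vanishing average probability of error. The values $d=-1$, $0$, and $\infty$ give the standard, causal, and noncausal relay channels, and $C_d\le C_\infty$. A channel is *rational* if its transition probabilities are rational.

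### B. Prior Work

- *Capacity bounds.* The bounds of [4] are $R_{\text{GP-PDF-CF}}\le C_\infty\le R_{\text{NUB}}$. For degraded channels $p(y_2|x_1)p(y_3|x_2,y_2)$ they give
$$C_\infty=\max\min\{I(X_1;Y_2),\ I(X_1,U;Y_3)-I(U;Y_2|X_1)\},$$
where the maximum is over $p(x_1)p(u|x_1,y_2)$ and functions $x_2(u,y_2)$. For relays with an orthogonal link, El Gamal, Gohari, and Nair [9] strengthened the cutset bound. When $Y_2$ is also independent of $X_1$, Ahlswede and Han [10] conjectured that compress–forward is optimal.

- *Computability.* Wydaeghe [11] constructed a Gaussian network with many relays whose capacity is noncomputable. His introduction reports two further results, which we know only through that account. Peng showed that no single algorithm approximates the capacities of all one-relay channels to within one bit. Also, a deterministic two-user interference channel can have a noncomputable sum capacity. Peng's statement is the closest to ours, but it leaves open whether each individual relay capacity is computable. We borrow from [11] the idea of giving geometrically decreasing shares of a block to an infinite list of tests.

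- *Subgroup tests.* Let $\mathcal K$ be a finite set of nontrivial words in the free group on a finite set $\Sigma$, and let $\mathcal F$ be a family of subsets of $\mathcal K$. In an action of the free group on a nonempty finite set, a point *fails* if the set of words of $\mathcal K$ that fix it is not in $\mathcal F$. We use the following result.

**Fact 1** ([5, Sec. 7], [6]). *From a Turing machine one can compute $(\Sigma,\mathcal K,\mathcal F)$ and a rational $\lambda>0$ with the following properties. If the machine halts, there are finite actions in which the fraction of failing points is arbitrarily small. Otherwise this fraction is at least $\lambda$ in every finite action.*

In [5] a test is a distribution over finitely many conditions of this type. Fact 1 follows by imposing all those that have positive probability.

## III. A Channel with Noncomputable Capacity

**Theorem 1.** *Let $\mathcal H$ be a computably enumerable set of positive integers. There are a rational relay channel, positive integers $R^*$ and $L$, and a computable sequence of even integers $0<j_1<j_2<\cdots$ such that*
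$$C_d=R^*+\frac{\alpha}{L},\qquad \alpha=\sum_{e\in\mathcal H}2^{-j_e},\tag{1}$$
*for every $d\in\mathbb Z\cup\{\infty\}$. In this channel $Y_2$ is independent of $X_1$, and the relay transmits only over an orthogonal noiseless link. If $\mathcal H$ is the halting set, the capacity is not computable.*

The last assertion follows from (1). Since $j_{e+1}\ge j_e+2$, approximations to $\alpha$ decide successively whether $1,2,\ldots$ belong to $\mathcal H$.

*Remark 1.* Consider a maximum, over freely chosen conditional pmfs on fixed finite alphabets, of a minimum of rational linear combinations of entropies. For a rational channel it is computable by grid search. The support lemma [8] puts both bounds of [4] in this form. Hence, when $\mathcal H$ is the halting set,
$$R_{\text{GP-PDF-CF}}<C_\infty<R_{\text{NUB}},$$
and every finite-letter extension of either bound is also loose. So is the compress–forward bound, and thus the formula conjectured in [10] fails. Formulas with unbounded auxiliary alphabets, such as the one for broadcast channels in [12], are not excluded.

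*Remark 2.* For any rational channel, $C_\infty=\sup_n\frac1n\max I(X_1^n;Y_3^n)$, with the maximum over input pmfs and relay functions. It can therefore be approximated from below, and its Turing degree is computably enumerable. By Theorem 1, every such degree occurs.

*Remark 3.* Taking parallel copies of the channel multiplies (1) by the number of copies. So for each $d$, no algorithm approximates $C_d$ on all rational channels to within a fixed additive constant.

We now describe the channel. Theorem 1 will follow from Theorems 2 and 3.

### A. Tiles

A *tile* has finitely many *ports*. Each port has a *side*, 0 or 1, and a *color*, which determines an ordered list of *pins*. The pins of a tile are joined in pairs by *strands*, some of which are *marked*. Certain tiles are designated *base* tiles and certain others *prize* tiles.

Take finitely many copies of tiles and a partial matching between side-0 and side-1 ports of equal color. Joining the corresponding pins of matched ports links the strands into paths and cycles, called *wires*. The result is an *assembly* if no wire contains two marked strands. An unmatched port is a *defect*.

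**Lemma 1.** *For each $\mathcal H$ there are a sequence $(j_e)$ as in Theorem 1, a finite set of tiles, and an integer $\Lambda$ such that:*

*(a) An assembly with $n$ base tiles and $D$ defects has at most $\alpha n+\Lambda D$ prize tiles.*

*(b) For each $\eta>0$, some assembly has $n\ge1$ base tiles, at most $\Lambda n$ tiles, at most $\eta n$ defects, and at least $(\alpha-\eta)n$ prize tiles.*

The proof is in Appendix A.

### B. Subspaces

For $k$ a multiple of 200, put
$$\theta=0.9,\qquad c=\theta k,\qquad \tau=0.095k,\qquad \phi(h)=\min\{h,k-h\}.$$
An *index* $\xi=(b_0,b_1,\ell)$ consists of two *tags* $b_0,b_1\in\{0,1\}^\tau$ and a *label* $\ell\in[1:K]$.

**Lemma 2.** *For each $K$ there are integers $k\ge200\log K$, $a$, and $m$, constants $\gamma,\delta_0>0$, a subspace $V\subseteq\mathbb F_2^k$, and binary $c\times k$ matrices $G_\xi$ of rank $c$ whose row spaces $A_\xi$ satisfy*
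$$\dim(A_\xi\cap V)=a+\ell.$$
*Moreover, let $\xi$ be any random index, and let $\delta$ be either $\tau-H(b_0)$ or $\tau-H(b_1)$. Then:*

*(a) Every random $Z\in\mathbb F_2^k$ independent of $\xi$ satisfies*
$$H(G_\xi Z|\xi)-\theta H(Z)+0.98\,\delta\ge\gamma\,\phi(H(Z)).$$

*(b) If $\delta\le\delta_0$ and $\xi^1,\ldots,\xi^m$ are independent copies of $\xi$, then*
$$\hat V=\sum_{I\subseteq[1:m],\ |I|=400}\ \bigcap_{i\in I}A_{\xi^i}$$
*equals $V$ with probability at least $2/3$.*

The proof is in Appendix B.

### C. The Channel

A *configuration* $q$ is a list of at most $\Lambda$ tiles from Lemma 1, at most one of which is a base tile. Let $\rho(q)$ be its number of prize tiles. Choose $g$ so that every configuration has at most $g$ strands and at most $g$ ports on each side. Add pinless ports of a new *blank* color until there are exactly $g$ on each side, and number the ports and strands.

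The sender's input $X_1$ consists of:

- a configuration $Q$ and two strings $\nu,\nu'\in\{0,1\}^g$;
- for each port $p$, two tags, a bit $t_p$, and a payload $P_p\in\mathbb F_2^{c/2}$;
- two further payload bits $P'$ and $P''$.

The $j$th strand *carries* the bit $\nu_j$ if it is marked and $\nu'_j$ otherwise. The label $\ell_p$ of port $p$ records $t_p$, the color of $p$, and the bits carried at its pins. Let $K$ be the number of possible labels, and apply Lemma 2. The tags and label of $p$ form its index $\xi_p$.

The relay observes $Y_2=((Z_p)_p,W)$. Here $Z_p\in\mathbb F_2^k$, and $W$ has one bit $W(q)$ for each configuration $q$. The observation is uniform and independent of $X_1$. The relay's input $X_2$ is a string of $gk+1$ bits.

The receiver observes $Y_3=(Y,X_2)$, where $Y$ consists of:

1. a *display* $B$, which shows $\nu$, the tag $b_0$ and bit $t_p$ of each side-0 port, and the tag $b_1$ of each side-1 port;
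2. the vector $G_{\xi_p}Z_p+(0,P_p)$ for each side-0 port and $G_{\xi_p}Z_p+(P_p,0)$ for each side-1 port;
3. the bit $P'\oplus W(Q)$;
4. the pair $(\Omega,\ P''\oplus\Theta\,\mathbf 1\{\Omega>\rho(Q)\})$, where $\Omega\in[1:L]$ and $\Theta\in\{0,1\}$ are fresh independent uniform variables.

The integer $L\ge\Lambda$ is chosen in Section V. The display has $g(2\tau+2)$ bits, and we set
$$R^*=g(2\tau+2+c)+1.$$

## IV. Lower Bound

**Theorem 2.** *For every $d$, $C_d\ge R^*+\alpha/L$.*

*Proof.* We transmit many blocks of length $n$, each following the same assembly.

*Codebook generation:* Fix $\eta>0$ and take the assembly of Lemma 1(b). Distribute its tiles among $n$ configurations $q_1,\ldots,q_n$. Extend its matching by pairing as many blank ports as possible, and call all these pairs *regular*. Pair the remaining ports arbitrarily, to obtain a bijection $\pi$ from side 0 to side 1. Each irregular pair contains a defect, so there are at most $\eta n$ of them.

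*Encoding:* In each block, the sender uses $q_1,\ldots,q_n$. It puts message bits in $B^n$, in the bits $P'$, and in the payloads of the regular pairs. Ports $p$ and $\pi(p)$ get the same tags and the same bit $t$. Every strand carries the bit of the marked strand on its wire, or 0 if there is none. Thus $B^n$ determines all indices, and the two ports of a regular pair have the same index. Across all blocks, the bits $P''$ form a codeword of a capacity-achieving erasure code.

*Relay encoding:* For each block the relay sends the $gn$ sums $Z_p+Z_{\pi(p)}$ and the bits $W_i(q_i)$. These are $n(gk+1)$ bits. It sends them a fixed number of blocks later, as required by $d$.

*Decoding:* The receiver reads $B^n$ and recovers each $P'$. For a regular pair with index $\xi$, it adds the two port outputs to $G_\xi(Z_p+Z_{\pi(p)})$ and obtains $(P_{\pi(p)},P_p)$. It treats $P''_i$ as erased when $\Omega_i>\rho(q_i)$.

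*Analysis of the probability of error:* Only the erasure code can fail. Its channel delivers on average $\sum_i\rho(q_i)/L$ bits per block. Hence every rate below $R^*-c\eta+(\alpha-\eta)/L$ is achievable. Let $\eta\to0$. ∎

## V. A Matching Upper Bound

**Theorem 3.** *If $L$ is sufficiently large, then $C_\infty\le R^*+\alpha/L$.*

Fix a code of length $n$, and write $X=X_1^n$ and $J=X_2^n$. Then $X$ is independent of $(Y_2^n,J)$. Let $\mathcal P_0$ and $\mathcal P_1$ be the ports on the two sides over all $n$ uses. Each has size $N=gn$. Put
$$\mathcal P=\mathcal P_0\cup\mathcal P_1,\quad Z=Z_{\mathcal P},\quad D=(G_{\xi_p}Z_p)_{p\in\mathcal P},\quad W_Q=(W_i(Q_i))_{i=1}^n,$$
and $\bar\rho=\sum_i\mathsf E\rho(Q_i)$. Define
$$\Delta_1=n\log|\mathcal Y|-H(Y^n|J),\qquad \varepsilon=\Delta_1+H(D,W_Q|X,J)-cN.$$
Since $H(Y^n|X,J)=H(D,W_Q|X,J)+n\log L+n-\bar\rho/L$, we have
$$I(X;Y_3^n)=I(X;Y^n|J)=nR^*+\bar\rho/L-\varepsilon.\tag{2}$$

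Below, $O(\varepsilon)$ denotes a quantity bounded by a constant times $\varepsilon$. **The constant never depends on $n$, the code, or $L$.** We repeatedly use that any collection of components of $Y^n$ has entropy, given $J$, within $\Delta_1$ of its maximum.

**Lemma 3.** *We have $\varepsilon\ge0$ and $\Delta_1=O(\varepsilon)$. There are fixed configurations $q_1,\ldots,q_n$ and a fixed bijection $\pi:\mathcal P_0\to\mathcal P_1$ such that*
$$\sum_{i=1}^n\mathsf P\{Q_i\ne q_i\}+\sum_{p\in\mathcal P_0}\mathsf P\{\ell_p\ne\ell_{\pi(p)}\}=O(\varepsilon).$$

*Proof. Step 1: Splitting the loss.* The chain rule gives $\varepsilon\ge\Delta_1+\Delta_2+\Delta_3$, where
$$\Delta_2=H(D|X,J)-\theta H(Z|J),\qquad \Delta_3=H(W_Q|X,J,Z)+\theta\bigl(H(Z|J)-kN\bigr).$$

Since $H(J)\le kN+n$, we have $H(Z|J)-kN\ge I(J;W^n|Z)-n$. Let $\iota_{iq}=I(W_i(q);J,Z,W^{i-1})\in[0,1]$, let $p_i$ be the pmf of $Q_i$, and let $q_i$ be a most likely value. The chain rule and the independence of the state bits give
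$$\begin{aligned}
\Delta_3&\ge\sum_i\Bigl(\sum_q\bigl[p_i(q)(1-\iota_{iq})+\theta\iota_{iq}\bigr]-\theta\Bigr)\\
&\ge\sum_i\Bigl(\sum_q\min\{p_i(q),\theta\}-\theta\Bigr)\ \ge\ 0.1\sum_i\mathsf P\{Q_i\ne q_i\}.
\end{aligned}\tag{3}$$

Let $\delta_p$ be $\tau$ minus the entropy of the tag displayed at $p$, so that $\sum_p\delta_p\le\Delta_1$. Let the random variable $h_p(S)$ be the entropy of $Z_p$ given the realized value of $(J,Z_S)$. Order $\mathcal P$ arbitrarily, and write ${<}p$ for the set of predecessors of $p$. Then
$$H(D|X,J)\ge\sum_pH(G_{\xi_p}Z_p\,|\,\xi_p,J,Z_{<p}).$$
Lemma 2(a), applied to each conditional law, gives $\Delta_2+0.98\Delta_1\ge\gamma\sum_p\mathsf E\phi(h_p({<}p))$. Therefore, **for every order**,
$$0.02\,\Delta_1+\gamma\sum_p\mathsf E\phi(h_p({<}p))+\Delta_3\le\varepsilon.\tag{4}$$
Together with (3), this proves everything except the claim about $\pi$.

For $T\subseteq\mathcal P$ define
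$$r(T)=H(Z_T|J)/k,\qquad \kappa(T)=r(T)+r(T^c)-r(\mathcal P).$$
The definition of $\Delta_3$ and (4) give $r(\mathcal P)\le N+O(\varepsilon)$.

The function $\kappa$ is nonnegative, submodular, and invariant under complementation. Hence its value on a fixed Boolean combination of sets is at most a constant times the sum of its values on those sets. Adding or removing one port changes it by at most 1.

For a random set $T$, Lovász's inequality for submodular functions [13] states that
$$\mathsf E\kappa(T)\ge\int_0^1\kappa(\{p:\mathsf P\{p\in T\}>u\})\,du.$$
Choosing $u\in(1/3,2/3)$ yields a rounding rule.

(R) *Let $S\subseteq\mathcal P'\subseteq\mathcal P$. Suppose $\mathsf P\{p\in T\triangle S\}\le1/3$ for all but $b$ ports of $\mathcal P'$. Then some fixed set $T'$ has $T'\cap\mathcal P'=S$ and $\kappa(T')\le3\mathsf E\kappa(T)+b$.*

*Step 2: Label classes have small $\kappa$.* For a tuple $A=(A_p)$ of subspaces of $\mathbb F_2^k$, let $Z[A]$ list the inner products of each $Z_p$ with the vectors of $A_p$. If a random vector has entropy $h$, its inner products with a $j$-dimensional subspace have entropy at least
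$$(j-k+h)^+\ge jh/k-\phi(h).$$
By the chain rule and (4), there is therefore a constant $c_1$ such that
$$F(A)=H(Z[A]\,|\,J)-\sum_p\frac{\dim A_p}{k}H(Z_p|J,Z_{<p})+c_1\varepsilon$$
is nonnegative for every $A$ and every order.

Take sums and intersections of tuples port by port. Entropy is submodular and dimension is modular, so
$$F(A+A')+F(A\cap A')\le F(A)+F(A').\tag{5}$$
For an input sequence $x$, write $A(x)=(A_{\xi_p})_p$. All its dimensions equal $c$, so $F(A(x))$ does not depend on the order. Also $\mathsf EF(A(X))=\Delta_2+c_1\varepsilon=O(\varepsilon)$.

Fix $x$. Use $m$ independent copies of $X$ to form the subspace $\hat V_p$ of Lemma 2(b) at every port. Put
$$A_p=A(x)_p\cap\hat V_p,\qquad T_j=\{p:\dim A_p\ge j\}.$$
By (5) and nonnegativity, $F(A)$ is at most a constant times the sum of $F(A(x))$ and the corresponding values for the $m$ copies. This bound holds for all orders at once.

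Now evaluate $F(A)$ with the ports ordered by increasing $\dim A_p$, and again with the order reversed. The first value minus the second is $\sum_{j=1}^k\kappa(T_j)$. The second value is nonnegative, so
$$\mathsf E\kappa(T_j)=O(F(A(x))+\varepsilon).$$

All but $\Delta_1/\delta_0$ ports have $\delta_p\le\delta_0$. At each such port, $\dim A_p=a+\ell_p(x)$ with probability at least $2/3$. Rule (R) with $\mathcal P'=\mathcal P$ gives $\kappa(\{p:\ell_p(x)\ge j\})=O(F(A(x))+\varepsilon)$ for each $j$. Take Boolean combinations and average over $x$. For every set $\mathcal L$ of labels,
$$\mathsf E\kappa(\{p:\ell_p\in\mathcal L\})=O(\varepsilon).\tag{6}$$

*Step 3: Every subset of $\mathcal P_0$ extends to a set with small $\kappa$.* Order $\mathcal P_0$ and let $\delta'_p=1-H(t_p|t_{<p})$. These bits are displayed, so $\sum_p\delta'_p\le\Delta_1$. Coupling one bit at a time, as in [14], and using Pinsker's inequality, we can couple $X$ with a uniform string $u\in\{0,1\}^{\mathcal P_0}$ so that $\mathsf P\{t_p\ne u_p\}\le\sqrt{\delta'_p}$.

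Fix $S\subseteq\mathcal P_0$. Couple a second copy $X'$ in the same way with the uniform string $u\oplus\mathbf 1_S$, and let $T=\{p\in\mathcal P:t_p\ne t'_p\}$. By (6), $\mathsf E\kappa(T)=O(\varepsilon)$. Moreover, $\mathsf P\{p\in T\triangle S\}\le1/3$ for all but $36\Delta_1$ ports of $\mathcal P_0$. By (R), there is a set $\Gamma(S)\subseteq\mathcal P_1$ with
$$\kappa(S\cup\Gamma(S))=O(\varepsilon),\tag{7}$$
uniformly in $S$.

*Step 4: Sets with small $\kappa$ cannot lie mostly on side 1.* Let $E_p$ consist of the tag displayed at $p$ and the half of the port output that has no payload. It has $\tau+c/2$ bits and is a function of $(\xi_p,Z_p)$. The index has $2\tau+\log K$ bits, and
$$(\tau+c/2)-(2\tau+\log K)\ge0.35k.$$
Since $(\tau+c/2)|T|-\Delta_1\le H(E_T|J)\le H(\xi_T)+kr(T)$, we obtain
$$r(T)\ge0.35|T|-O(\varepsilon).\tag{8}$$

Now split $\mathcal P_0$ into $S$ and $S'$. By (7) and the independence of $X$ from $(Z,J)$,
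$$I(E_{S'};Z_S|J)\le I(Z_{S'};Z_S|J)=O(\varepsilon).\tag{9}$$
Thus $E_{S'}$ still has entropy within $O(\varepsilon)$ of its maximum given $(J,Z_S)$. Given a realized value of $(J,Z_S)$, the entropy of $E_p$ is at most $2\tau+\log K+h_p(S)$. Hence
$$\sum_{p\in S'}\mathsf E\bigl(0.35k-h_p(S)\bigr)^+=O(\varepsilon).\tag{10}$$

Order the ports with $\mathcal P_0$ first, in uniformly random order. Each of the first $\lceil N/2\rceil$ ports is, given its predecessors, uniform among at least $N/2$ candidates. By (10), the sum of $(0.35k-h_p({<}p))^+$ over these ports has expectation $O(\varepsilon)$. Combine this with (4) and the inequality
$$k-h\le3\phi(h)+3(0.35k-h)^+,\qquad 0\le h\le k.$$
It follows that $\mathsf E(|S|-r(S))=O(\varepsilon)$ for a uniform subset $S\subseteq\mathcal P_0$ of size $\lceil N/2\rceil$ or $\lfloor N/2\rfloor$.

Applying this to both halves and using (9) gives $r(\mathcal P_0)\ge N-O(\varepsilon)$. Consequently $r(S)\ge|S|-O(\varepsilon)$ for all $S\subseteq\mathcal P_0$. For any $T\subseteq\mathcal P$, therefore,
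$$r(T)=\kappa(T)+r(\mathcal P)-r(T^c)\le\kappa(T)+|T\cap\mathcal P_0|+O(\varepsilon).$$
With (8), this gives
$$0.35|T|\le|T\cap\mathcal P_0|+\kappa(T)+O(\varepsilon).\tag{11}$$

*Step 5: Extracting the bijection.* We use a dictatorship test in the style of [15]. Identify subsets with binary strings. For $p\in\mathcal P_1$, let $f_p(S)=\mathbf 1\{p\in\Gamma(S)\}$. Draw independent uniform sets $S_1,S_2,S_3\subseteq\mathcal P_0$, and let $\eta_p$ be the probability that at least one of the following identities fails:
$$\begin{gathered}
f_p(S_1\triangle S_2)=f_p(S_1)\oplus f_p(S_2),\qquad f_p(\mathcal P_0\setminus S_1)=1-f_p(S_1),\\
f_p(\operatorname{maj}(S_1,S_2,S_3))=\operatorname{maj}(f_p(S_1),f_p(S_2),f_p(S_3)).
\end{gathered}$$
The ports violating an identity form a Boolean combination of at most four sets $S\cup\Gamma(S)$, and this combination misses $\mathcal P_0$. So (7) and (11) give $\sum_p\eta_p=O(\varepsilon)$.

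By the analysis of the linearity test [16], $f_p$ differs from the parity of some set $I$ of coordinates on at most a fraction $\eta_p$ of inputs. If $I$ is empty, the second identity forces $\eta_p\ge1/3$. If $|I|\ge2$, the parity violates the third identity with probability
$$\tfrac12\Bigl(1-\tfrac32\,2^{-|I|}+\tfrac12(-2)^{-|I|}\Bigr)\ge\tfrac38,$$
which forces $5\eta_p\ge3/8$. In every case there is a coordinate $\psi(p)\in\mathcal P_0$ such that $f_p(S)\ne\mathbf 1\{\psi(p)\in S\}$ with probability at most $14\eta_p$.

By (7), $\kappa(S\cup\psi^{-1}(S))=O(\varepsilon)$ on average over uniform $S$. The same bound holds for each fixed $S$, because $S$ is the symmetric difference of the two uniform sets $S_1$ and $S_1\triangle S$.

Take $S=\{p:|\psi^{-1}(p)|\ge2\}$ and $T=S\cup\psi^{-1}(S)$. Then $|T\cap\mathcal P_0|\le|T|/3$. Since $0.35>1/3$, (11) gives $|T|=O(\varepsilon)$. Changing $\psi$ at $O(\varepsilon)$ ports therefore turns it into a bijection $\pi^{-1}$, and $\kappa(S\cup\pi(S))=O(\varepsilon)$ for all $S$.

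Finally, let $T$ be any set and put $S=T\cap\mathcal P_0$. The set $T\triangle(S\cup\pi(S))$ misses $\mathcal P_0$, so by (11) its size is $O(\kappa(T)+\varepsilon)$. Apply this to each class $T=\{p:\ell_p=\ell\}$ and use (6). This proves the lemma. ∎

*Proof of Theorem 3.* Take the tiles in the configurations $q_1,\ldots,q_n$ of Lemma 3. Call a pair $(p,\pi(p))$ *spoiled* in a realization of $X$ if its labels differ, or if $Q_i\ne q_i$ at either of its two times. The expected number of spoiled pairs is $O(\varepsilon)$. A pair whose colors under $(q_i)$ differ is always spoiled. Matching the tile ports by $\pi$ wherever the colors agree thus leaves $O(\varepsilon)$ defects.

Some wires may have several marks. On a wire with $v\ge2$ marks, take $v-1$ segments joining consecutive marks. Each marked strand corresponds to a fixed position of $\nu^n$. Let $\beta_s$ be the probability that the bits at the two ends of segment $s$ differ.

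If these bits differ, the segment passes through a spoiled pair. Each pair meets at most $2g$ segments, so $\sum_s\beta_s=O(\varepsilon)$. On the other hand, the modulo-2 sums of the end bits are linearly independent functions of $\nu^n$. Hence
$$\sum_s(1-H_2(\beta_s))\le\Delta_1,$$
where $H_2$ is the binary entropy function. The function $\beta+1-H_2(\beta)$ has a positive minimum on $[0,1]$, so there are $O(\varepsilon)$ segments.

Unmatch one pair on each segment, and one on the remaining arc of each closed wire with several marks. This gives an assembly with at most $n$ base tiles and $O(\varepsilon)$ defects. By Lemmas 1(a) and 3,
$$\bar\rho\le\sum_i\rho(q_i)+O(\varepsilon)\le\alpha n+c_2\varepsilon,$$
where $c_2$ does not depend on $L$. Choose $L\ge c_2$. Then (2) gives $I(X;Y_3^n)\le n(R^*+\alpha/L)$, and Fano's inequality completes the proof. ∎

*Remark 4.* The alphabets of this channel are very large. The argument says nothing about binary or Gaussian relay channels.

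## Appendix A: Proof of Lemma 1

**Claim 1.** *From $e$ one can compute an integer $m_e\ge1$ and a finite set $\mathcal T_e$ of tiles, each with at most four ports, as follows. If $e\in\mathcal H$, there are nonempty assemblies with arbitrarily few defects per tile. Otherwise, an assembly with $D$ defects has at most $m_eD$ tiles.*

*Proof.* Apply Fact 1 to a machine that halts exactly when $e\in\mathcal H$. We first allow $2|\Sigma|$ ports.

A tile represents a point $x$ and has one port on each side for each generator $s$. Its side-0 port is meant to match the side-1 port of $sx$. Each occurrence of $s^{\pm1}$ in a word of $\mathcal K$ gives a pin to both ports. For $s$, the side-0 pin is an *exit* and the side-1 pin an *entry*. For $s^{-1}$ the roles are reversed.

Read each word in the order in which its letters act. A strand joins the entry of each letter to the exit of the next. A *closing* strand joins the entry of the last letter to the exit of the first.

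Each pin has a value in $\{0,1,2,3\}$, and a port's color records its generator and pin values. Nonclosing strands are unmarked and join equal values. A closing strand is either marked and joins two zeros, or is unmarked and joins distinct nonzero values. We admit a tile if the set of words with marked closing strands belongs to $\mathcal F$.

Given an action and a word $w$, give the step $x\mapsto wx$ the value 0 when $wx=x$. On the other cycles of $w$, use $1,2,3$ so that consecutive steps differ. The points that do not fail then form an assembly with at most $2|\Sigma|$ defects per failing point.

Conversely, extend the matchings of an assembly with $D$ defects to permutations. For all but $D\sum_w|w|$ points $x$, the paths from $x$ along the words of $\mathcal K$ use only the original matchings. Consider such an $x$. If its closing strand for $w$ is marked, so is the one at $wx$. They lie on one wire, so $wx=x$. If it is unmarked, its two values differ, so $wx\ne x$. Thus $x$ does not fail. When $e\notin\mathcal H$, there are therefore at most $D\sum_w|w|/\lambda$ tiles.

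To reduce to four ports, cut each tile into a path of $|\Sigma|$ pieces, one for each generator. Join consecutive pieces by ports whose color names the tile and the position, and route the strands through them. An assembly of pieces with $D$ defects has at most $D$ incomplete paths. Deleting these leaves an assembly of whole tiles with at most $(2|\Sigma|+1)D$ defects. This gives a computable $m_e$. ∎

Run a machine that prints $\mathcal T_1,m_1,\mathcal T_2,m_2,\ldots$, with each $m_e$ in unary. Let $j_e$ be twice the time at which it finishes printing $m_e$. Define an infinite family $\mathcal M$ of tiles, each with at most six ports.

- A *node* of level $j\ge0$ has an optional side-0 port of color $j$. If $j=0$, it is a base tile. Otherwise it also has two side-1 ports of color $j-1$. A node of level $j_e$ may have a further side-0 port of color $(e,0)$, in which case it is a prize tile.
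- For each tile of $\mathcal T_e$ and each $i\in[1:m_e]$, there is a copy with a side-1 *counter* port of color $(e,i-1)$. If $i<m_e$, it also has a side-0 counter port of color $(e,i)$.

The new ports have no pins, and the original colors of each $\mathcal T_e$ are kept distinct from all other colors. Each description includes $j$ or $j_e$ in unary. Then descriptions have length polynomial in this number, and membership in $\mathcal M$ is decidable in polynomial time.

**Claim 2.** *An $\mathcal M$-assembly with $n$ base tiles and $D$ defects has at most $\alpha n+D$ prizes.*

*Proof.* Let $N_j$ count the nodes of level $j$, and let $D_j$ count their unmatched side-1 ports. Then $2N_j\le N_{j-1}+D_j$, so
$$N_j\le2^{-j}n+\sum_{i\le j}2^{i-j-1}D_i.$$
The prizes with $e\in\mathcal H$ therefore number at most $\alpha n+\sum_iD_i$.

For $e\notin\mathcal H$, suppose there are $R_e$ prizes of level $j_e$, $D'_e$ defects with colors $(e,i)$, and $D''_e$ defects with colors from $\mathcal T_e$. At least $R_e-D'_e$ of these prizes start disjoint complete chains of $m_e$ tiles. Claim 1 gives $m_e(R_e-D'_e)\le m_eD''_e$, so $R_e\le D'_e+D''_e$. Summing proves the claim. ∎

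We next simulate $\mathcal M$ by a finite set, using the familiar idea of macro-tiles (see [17]).

**Claim 3.** *There is a finite tile set $\mathcal T$ with the following properties.*

*(i) Each $\mathcal M$-assembly gives a $\mathcal T$-assembly with the same numbers of base and prize tiles. Each tile is replaced by a number of tiles polynomial in its description length, and each of its defects by at most polynomially many defects.*

*(ii) Each $\mathcal T$-assembly with $D$ defects gives an $\mathcal M$-assembly with at most $66D$ defects, no more base tiles, and at most $11D$ fewer prizes.*

*Proof.* Write a tile of $\mathcal M$ on a tape with seven tracks. Each port occupies one of the first six tracks. That track holds a start symbol in the first cell, then the color, one symbol per pin, and an end symbol. Every occupied cell also records the side of the port. The seventh track lists the strands and marks, and its first cell says whether the tile is a base or prize tile.

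Take a polynomial-time machine accepting exactly these descriptions. The standard encoding of computations by Wang tiles gives a finite set of squares whose tilings of rectangles are the accepting tableaux, with the input in the bottom row. Make the interior edges into ports, with north and east on side 0. Their colors distinguish horizontal from vertical neighbors and record which rows and columns are on the boundary. The lower left tile, called the *corner*, inherits the base or prize designation. Add the following features.

1. Each occupied cell of the first six input tracks has an *outer* port on the recorded side, colored by its symbol. Start symbols occur only at corners.
2. The outer port of a pin symbol has a pin whose wire runs up its column. Before accepting, the machine processes the listed strands. Its head collects the wire of one pin, carries it to the other, and joins them, adding a mark if required.
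3. A closed wire runs through the four tiles around each interior vertex. It is marked in the lower left one.
4. Consecutive outer ports of a track are joined by a wire, using one new pin on each. On side 0 this wire is marked in the second tile. On side 1 it is unmarked.

These features need only finitely many tiles, each with at most ten ports. For (i), replace each tile by its rectangle and match tracks cell by cell. The wires of item 4 close up with one mark each.

For (ii), define the *territory* of a corner as the tiles reached from it by walking east and then north. These walks can be reversed uniquely, so they do not repeat tiles and the territories are disjoint. Call a corner *good* if no tile in or adjacent to its territory has a defect. At most $11D$ corners are not good.

In a good territory, item 3 forces every walk east, north, west, south around a square to return to its start, since otherwise a wire would have two marks. Row by row, the territory is thus a rectangle. It is an accepting tableau and represents a tile of $\mathcal M$ with the correct wiring.

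If two start ports of good corners are matched, item 4 forces the next ports of the two tracks to be matched, and so on to the end symbols. The represented ports then have equal colors and correctly joined pins. This gives an $\mathcal M$-assembly. Each of its defects comes from a start port matched to a corner that is not good, so it has at most $66D$ defects. ∎

Claims 2 and 3(ii) give Lemma 1(a) for any $\Lambda\ge77$.

For (b), choose $E$ with $\sum_{e>E}2^{-j_e}\le\eta$. Build complete binary trees of height $j_E$ on $n$ base nodes. For each $e\in\mathcal H$ with $e\le E$, make all $n2^{-j_e}$ nodes of level $j_e$ prizes and attach a chain of $m_e$ tiles to each. For suitably divisible $n$, the tiles in these chains can form disjoint copies of an assembly from Claim 1.

Now apply Claim 3(i). Only finitely many $e$ are used, so the assemblies from Claim 1 can be chosen to leave at most $\eta n$ defects. Since $m_e\le j_e$, the number of tiles is at most $n\sum_j2^{-j}\operatorname{poly}(j)$ for a fixed polynomial. This is at most $\Lambda n$, with $\Lambda$ independent of $\eta$. ∎

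## Appendix B: Proof of Lemma 2

We first choose a large integer $\sigma\ge2$ with $a=2\sigma+1\ge K$, then $m$, and finally $k$.

*Construction.* Identify the field $\mathbb F_{2^a}$, as a set, with pairs $(s,i)\in\{0,1\}^{2\sigma}\times\{0,1\}$. Embed $V=\mathbb F_{2^a}^4$ as a subspace of $\mathbb F_2^k$, and put $V_u=\mathbb F_{2^a}\cdot(1,u,u^2,u^3)$. Any four distinct $V_u$ have direct sum $V$. Choose binary subspaces with
$$V_{(s,0)}\subseteq P_{s,\ell}\subseteq V_{(s,0)}+V_{(s,1)},\qquad\dim P_{s,\ell}=a+\ell.$$
Those with different $s$ intersect trivially.

For an index $\xi$, let $s$ consist of the first $\sigma$ bits of each tag. Independently for each $\xi$, choose $A_\xi$ uniformly among the $c$-dimensional subspaces containing $P_{s,\ell}$, conditioned on $A_\xi\cap V=P_{s,\ell}$. The conditioning event has probability at least $1-2^{4a-0.1k}\ge1/2$.

For a subspace $U$ of dimension $w$, define
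$$e(\xi,U)=\theta w-\dim(A_\xi\cap U).$$
This is always at least $-0.09k$, and it vanishes if $w\in\{0,k\}$.

*Counting indices with small $e$.* Fix $U$ with $0<w<k$. Call $s$ *exceptional* if $\dim(P_{s,\ell}\cap U)>w/2$ for some $\ell$. At most one $s$ is exceptional.

Put $u=\dim(P_{s,\ell}\cap U)\le\min\{w,2a\}$. For a possible value $e$ of $e(\xi,U)$, define the integers
$$i=0.9w-u-e,\qquad j=0.1(k-w)-e.$$
Modulo $P_{s,\ell}$, this value means that $A_\xi$ meets $U$ in dimension $i$. A union bound over the $i$-dimensional subspaces of the image of $U$ gives
$$\mathsf P\{e(\xi,U)=e\}\le2\cdot4\cdot2^{i(w-u-i)}2^{-i(k-c)}=8\cdot2^{-ij}.$$

Call $\xi$ *weak* if $s$ is not exceptional and $e<0.05$. Then $i,j\ge1$ and $i+j\ge0.1k-0.1$, so $ij\ge0.1k-2$.

Call $\xi$ *bad* if $e<-0.2a-3$. Then $i,j\ge3$ and $i+j\ge0.1k-2a$, so $ij\ge0.3k-6a-9$.

There are $K2^{0.19k}$ indices. As $k\to\infty$, the expected numbers of weak and bad indices are thus $O(k2^{0.09k})$ and $O(k2^{-0.11k})$. A sum of independent indicators with mean $\mu$ reaches $t\ge\mu$ with probability at most $(3\mu/t)^t$, and there are at most $2^{k^2}$ subspaces. For large $k$ we can therefore fix the $A_\xi$ so that every $U$ has at most $2^{0.092k}$ weak indices and at most $20k$ bad ones.

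Choose either tag position. Let $e^*(b)$ be the minimum of $e(\xi,U)$ over indices whose tag in that position is $b$. With $\beta=0.97$,
$$\begin{aligned}
2^{-\tau}\sum_b2^{-e^*(b)/\beta}\le{}&2^{-0.05/\beta}+\bigl(2^{-\sigma}+2^{-0.003k}\bigr)2^{(0.2a+3)/\beta}\\
&+20k\,2^{-0.095k+0.09k/\beta}.
\end{aligned}$$
For large $\sigma$ and then large $k$, this is at most $2^{-0.04/\beta}$. The variational formula for relative entropy now gives, for every law of $\xi$,
$$\mathsf Ee(\xi,U)+0.97\,\delta\ge0.04\qquad\text{whenever }0<\dim U<k.\tag{12}$$

*Proof of (a).* Fix the law of $\xi$, and let $\Psi(Z)=H(G_\xi Z|\xi)-\theta H(Z)$. The minimum of $\Psi$ is attained on a subspace. This is a case of the discrete Brascamp–Lieb theorem [18]; we need the following proof by doubling, in the manner of [19].

If $Z'$ is an independent copy of $Z$, then
$$2H(G_\xi Z|\xi)\ge H(G_\xi(Z+Z')|\xi)+H(G_\xi Z|\xi,Z+Z'),$$
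whereas $2H(Z)=H(Z+Z')+H(Z|Z+Z')$. So if $Z$ minimizes $\Psi$, then $Z+Z'$ does too. Doubling squares the Fourier coefficients of the law, so the iterates converge to the uniform law on some subspace $U^\perp$. For that law, $\Psi=\mathsf Ee(\xi,U)$.

By (12), $\Psi\ge-0.97\delta$ always. If $\delta\ge0.02$, then $\Psi+0.98\delta\ge0.0002$, which proves (a) for any $\gamma\le0.0002/k$.

Now suppose $\delta\le0.02$. Then $\mathsf Ee(\xi,U)\ge0.02$ for all proper nonzero $U$, so $\Psi\ge0$. Taking $U$ to be a line or a hyperplane gives, for every $z\ne0$,
$$\mathsf P\{z\in A_\xi\}\le\theta-0.02,\qquad\mathsf P\{G_\xi z\ne0\}\ge\theta+0.02.\tag{13}$$
We examine $\Psi$ as a function of the pmf $p$ of $Z$, with $k$ fixed.

Near the uniform law,
$$k-H(Z)=\frac{1+o(1)}{2\ln2}\sum_{z\ne0}\hat p(z)^2,\qquad\hat p(z)=\mathsf E(-1)^{\langle z,Z\rangle}.$$
For each index, $c-H(G_\xi Z)$ has the same expansion with the sum restricted to $A_\xi$. By (13), $\Psi\ge0.01(k-H(Z))$ near the uniform law.

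Near a point mass, which we may translate to zero,
$$H(GZ)=\sum_{z:\,Gz\ne0}p(z)\log\frac1{p(z)}+O(1-p(0))$$
for every matrix $G$, and $1-p(0)=o(H(Z))$. By (13), $\Psi\ge0.01H(Z)$ near each point mass. None of these neighborhoods depends on the law of $\xi$.

There are no other zeros of $\Psi$. Indeed, a zero is a minimizer, so its doubling iterates are zeros. Their limit must be a point mass or the uniform law on $\mathbb F_2^k$. In the first case $Z$ is constant. In the second, the local bound forces some iterate to be uniform, and then the Fourier coefficients show that $Z$ is uniform.

The laws of $\xi$ with $\delta\le0.02$ form a compact set. So $\Psi$ has a uniform positive lower bound outside the above neighborhoods. This proves (a).

*Proof of (b).* First suppose $\delta=0$. At least four values of $s$ then have probability at least $2^{-2\sigma}$. Choose $m$, depending only on $\sigma$, so that with probability at least $0.99$ each of four such values occurs at least 400 times. In that event $\hat V\supseteq V$.

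Let $z\notin V$. For $U=\{0,z\}$, no $s$ is exceptional, and every index with $z\in A_\xi$ is weak. Each index has probability at most $2^{-\tau}$, so $\mathsf P\{z\in A_\xi\}\le2^{-0.003k}$. Therefore, for large $k$,
$$\mathsf P\{\hat V\not\subseteq V\}\le\binom m{400}2^k\,2^{-1.2k}\le0.01.$$

If $\delta\le\delta_0$, Pinsker's inequality puts the law of $\xi$ within total variation distance $\sqrt{\delta_0}$ of a law with a uniform tag. Hence $\mathsf P\{\hat V=V\}\ge0.98-m\sqrt{\delta_0}$, which is at least $2/3$ for small $\delta_0$. ∎
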